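\documentclass[draftclsnofoot,onecolumn,11pt]{IEEEtran}

\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage{algpseudocode,algorithm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{assumption}{Assumption}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}
\title{Subspace Clustering by Quorum Decisions\\ in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In subspace clustering, unlabeled observations are drawn from a union of $k$ unknown subspaces of $\R^d$, and the task is to find the subspaces. For arbitrary arrangements, the known guarantees are exponential in $k$. In this paper, we show that this dependence can be avoided for noiseless zero-mean Gaussian data. The covariance is unknown and may \emph{differ} from one subspace to the next. The subspaces may have any dimensions, and they may intersect, be nested, or be nearly parallel. We first construct a mask under which a rough normal vector to one subspace can be refined at a geometric rate. We then develop a quorum rule by which a few observations commit the search to a single subspace, and a classification scheme that splits the data. When the covariances are well-conditioned on their subspaces and the mixing weights are at least $1/\mathrm{poly}(k)$, the resulting algorithm recovers all subspaces exactly in time $\mathrm{poly}(d,\log(1/\Delta))\cdot k^{O(\log k)}$, where $\Delta$ measures their separation. For mixtures of linear regressions with model-dependent regressor covariances, this lowers the best known dependence on $k$ from exponential to $k^{O(\log k)}$.
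\end{abstract}

\section{Introduction}
Data produced by several linear models at once are common in signal processing. Trajectories of rigidly moving objects, images of different faces under changing light, and records of a switched linear system are all modeled by unions of subspaces \cite{Vidal11,Bako11}. The observations carry no labels, so the models have to be told apart and estimated at the same time. This task is known as subspace clustering.

In \cite{TuSayed}, Tu and Sayed studied a network whose agents observe one of two regression models. They showed that ordinary cooperation drifts to a blend of the two, and they proposed to pursue just one. A randomized quorum rule, in which support is raised to a power, commits the network to one model, no matter which. Updates that come from the other model are then masked, and adaptation proceeds without bias. We carry this idea of \emph{committing and then masking} over to a setting that they do not consider, where there are $k$ models and no two observations are known to share one. None of their results is needed in our proofs.

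We ask whether an arbitrary arrangement of $k$ subspaces can be recovered in time that is subexponential in $k$. There are three difficulties. First, the subspaces may overlap in all but one dimension, so that observations from the same subspace are hardly more alike than observations from different ones. Second, each model has its own unknown covariance, so the data cannot be whitened and a model is not described by a single vector. Third, moments of low order resolve a subspace only coarsely, whereas separating the data takes a very accurate estimate. We answer the question affirmatively for well-conditioned Gaussian data (Theorem \ref{thm:main}).

Earlier guarantees fall into three groups. The methods in the first group run in polynomial time but need favorable instances, such as subspaces with small mutual affinity \cite{EV13,SC12}, or a subspace whose share of the data exceeds its share of the dimensions \cite{HM13}. Those in the second group apply to general arrangements but are exponential in $k$. The algebraic method of \cite{GPCA} takes time $d^{O(k)}$, and list-decodable subspace recovery takes time $d^{\mathrm{poly}(k)}$ \cite{RY20,BK21}. Anderson \emph{et al.} \cite{ABBKS} cluster zero-mean Gaussians in time $\mathrm{poly}(d)f(k)$, where, to our knowledge, the available bound on $f$ is at least exponential. (These methods do not need our conditioning assumption, and several tolerate outliers.) The work whose assumptions are closest to ours is that of Li and Liang \cite{LL18}. It treats the hyperplanes that arise from noiseless regressions with different well-conditioned Gaussian covariances, at a cost exponential in $k^2$.

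The third group does better in $k$, but only for hyperplanes or regressions with \emph{isotropic} data. Chen, Li, and Song \cite{CLS20} obtained subexponential time for these two problems, and they noted that the heterogeneous setting of \cite{LL18} lies outside their framework. Diakonikolas and Kane \cite{DK20} obtained quasi-polynomial time. The recent polynomial-time density estimators for regression and location mixtures \cite{DK25,DD26} also rely on a known common covariance. We are not aware of any earlier subexponential bound for subspaces of general dimension, even with isotropic data, or for hyperplanes with unknown covariances.

Several of our tools come from elsewhere. Driving down the smallest variance and peeling off components go back to \cite{LL18,CLS20}, and restricting attention to small residuals appears in \cite{DK20}. Rounding a sum-of-squares relaxation by reweighting is due to Barak, Kelner, and Steurer \cite{BKS15}. Rounding by conditioning on an observation is used in \cite{KKK19,BK21}. Moment relaxations are used to find separating directions in \cite{BS23,ABBKS}, the latter for dimension reduction, and spectral analysis of $xx^T$ is used in \cite{DKLPP23}. What is new here is a quorum of logarithmic size that rounds the relaxation in every codimension, together with a mask that turns each further bit of accuracy into the same coarse problem.

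\section{Data Model and Main Result}
We write random quantities in boldface. The symbol $\|\cdot\|$ denotes the Euclidean or operator norm, $\|\cdot\|_F$ denotes the Frobenius norm, logarithms are natural, and $O(\cdot)$ hides only absolute constants. The observations are independent copies of
\begin{equation}\label{eq:model}
\bx\sim\sum_{i=1}^k p_i\,\mathcal{N}(0,R_i),\qquad \bx\in\R^d .
\end{equation}
Let $U_i\neq\{0\}$ be the range of $R_i$, and let $P_i$ be the orthogonal projector onto $U_i$. None of $k$, $p_i$, $R_i$, or $\dim U_i$ is known. Subspaces may repeat, and some may equal $\R^d$.

\begin{assumption}[Weights and conditioning]\label{as1}
There are known numbers $\alpha\in(0,1/2]$ and $\kappa\geq1$ such that, for all $i$,
\begin{equation}
p_i\geq\alpha\qquad\text{and}\qquad \kappa^{-1}P_i\preceq R_i\preceq P_i .
\end{equation}
\end{assumption}
\begin{assumption}[Resolution]\label{as2}
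There is a known $\Delta\in(0,1/2]$ such that, for every index set $\mathcal{I}$, all nonzero eigenvalues of $\sum_{i\in\mathcal{I}}P_i$ are at least $\Delta^2$.
\end{assumption}
\noindent Assumption \ref{as1} implies $k\leq1/\alpha$. Every finite arrangement satisfies Assumption \ref{as2} for some $\Delta$, and only $\log(1/\Delta)$ will enter the cost. For hyperplanes, $\Delta$ is comparable to the smallest angle between two distinct ones. We count operations on real numbers, with exact eigendecompositions and random sampling available.

\begin{thm}\label{thm:main}
Under Assumptions \ref{as1}--\ref{as2}, the algorithm of Section \ref{sec:alg} outputs exactly the set $\{U_1,\ldots,U_k\}$ with probability at least $0.9$. The number of observations and the running time are at most
\begin{equation}\label{eq:cost}
\big(d\log(2/\Delta)\big)^{O(1)}\cdot(\kappa/\alpha)^{O(\kappa\log(1/\alpha))}.
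\end{equation}
\end{thm}
\begin{proof}
See Appendix \ref{app:main}.
\end{proof}
\noindent Since the output is exact, a majority vote over repeated runs makes the failure probability as small as desired. The data can then be clustered: almost surely, the smallest recovered subspace that contains an observation is the one from which it was drawn.

It is instructive to see why averaging fails. The conventional estimate of a normal vector is the least eigenvector of $\E\bx\bx^T=\sum_ip_iR_i$. For isotropic data on the $d$ coordinate hyperplanes with equal weights, this matrix is $(1-1/d)I$ and favors no direction. We shall instead drive down $\min_iv^TR_iv$. The following parameters are used throughout:
\begin{equation}\label{eq:par}
\gamma\triangleq\frac{1}{1000\kappa},\qquad
\epsilon\triangleq\frac{\gamma}{338},\qquad
m\triangleq\left\lceil\frac{3}{\epsilon}\log\frac{32}{\alpha^2}\right\rceil=O\!\left(\kappa\log\frac1\alpha\right).
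\end{equation}

\section{Masked Descent Strategy}\label{sec:mask}
In this section we reduce the computation of an accurate normal vector to a sequence of coarse searches.

\subsection{The Search Problem}
A mixture $\sum_i\pi_i\,\mathcal{N}(0,S_i)$ in dimension at most $d+1$ is called \emph{$\rho$-admissible} if it has at most $1/\alpha$ components and
\begin{equation}
0\preceq S_i\preceq I,\qquad\|S_i-S_j\|_F\leq\rho\qquad\text{for all }i,j .
\end{equation}
We always take $\rho\geq7$. Let $e$ be the first coordinate vector, and introduce two search sets:
\begin{equation}
\cS_1\triangleq\{v:\|v\|=1\},\qquad
\cS_2\triangleq\{e+u:\ u\perp e,\ \|u\|\leq5\}.
\end{equation}
Component $i$ is a \emph{target} for $\cS\in\{\cS_1,\cS_2\}$ if $\pi_i\geq\alpha/2$ and $S_in=0$ for some $n\in\cS$ with $\|n\|^2\leq2$. A search over $\cS$ draws observations from the mixture and returns either one vector or nothing. It is \emph{correct} if
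\begin{enumerate}
\item any vector $v$ that it returns lies in $\cS$ and satisfies $\min_jv^TS_jv\leq\gamma$; and
\item it returns a vector whenever a target exists.
\end{enumerate}
The index that attains the minimum need not be the target. We construct such a search in Section \ref{sec:quorum} and take it as given for now.

\subsection{Construction of the Mask}
Let $v_t$ be the estimate at step $t\geq0$. Set $\tau_t\triangleq2^{-t}\sqrt{\kappa\gamma}$. For each observation $\bx$, form the scaled residual $\bz=v_t^T\bx/\tau_t$ and
\begin{equation}\label{eq:mask}
\text{with probability }\exp(-\bz^2/2),\ \text{ keep }\ \by=\tfrac{1}{\sqrt2}\,\mathrm{col}\{\bz,\bx\};\quad\text{otherwise discard it.}
\end{equation}
Run a search over $\cS_2$ on the vectors that are kept. If it returns $\mathrm{col}\{1,u\}$, update
\begin{equation}\label{eq:update}
v_{t+1}=v_t+\tau_tu .
\end{equation}
The mask is Gaussian for a reason. It leaves every component Gaussian and supported on its own subspace, while it caps the variance of the magnified residual at one.

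\subsection{Convergence Analysis}
\begin{thm}\label{thm:descent}
Let Assumption \ref{as1} hold and let $\|R_i-R_j\|_F\leq\rho$ for all $i,j$. Suppose that $\|v_0\|=1$ and $\min_iv_0^TR_iv_0\leq\gamma$. As long as all earlier searches were correct,
\begin{equation}\label{eq:rate}
\min_i v_t^TR_iv_t\leq4^{-t}\gamma\qquad\text{and}\qquad\|v_t\|\geq1/2 .
\end{equation}
Moreover, the mask (\ref{eq:mask}) at step $t$ keeps an observation with probability at least $\alpha/2$, and it produces a $\rho$-admissible mixture that has a target for $\cS_2$.
\end{thm}
\begin{proof}
See Appendix \ref{app:descent}.
\end{proof}
\noindent The model that attains the minimum in (\ref{eq:rate}) may change from step to step, and this does no harm.

\section{Decision-Making by Quorum}\label{sec:quorum}
We now construct the search. Throughout this section, $\by$ is drawn from a $\rho$-admissible mixture, $\cS$ is one of the two search sets, and $\delta'\in(0,1)$ is a failure probability.

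\subsection{Reduction of the Dimension}
The first step confines the search to a subspace whose dimension does not depend on $d$.
\begin{lem}\label{lem:dim}
In time $(d\rho m/(\alpha\delta'))^{O(1)}$, one can compute a subspace $V$ that contains $e$ and has dimension $D\leq(\rho m/\alpha)^{O(1)}$ such that, with probability at least $1-\delta'$, the following holds. If component $i$ is a target for $\cS$, then some $v\in\cS\cap V$ satisfies $v^TS_iv\leq1/m$.
\end{lem}
\begin{proof}
See Appendix \ref{app:dim}.
\end{proof}
We parametrize $\cS\cap V$ by unit vectors $\omega\in\R^D$. For $\cS_1$, we set $v(\omega)=Q\omega$, where the columns of $Q$ are an orthonormal basis of $V$. For $\cS_2$, we set $v(\omega)=e+5Q\omega$, where $Q$ consists of an orthonormal basis of $V\cap e^\perp$ followed by one zero column. In both cases,
\begin{equation}
a_i(v)\triangleq v^TS_iv/26\in[0,1]\qquad\text{for }v\in\cS .
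\end{equation}

\subsection{The Quorum Rule}
Each observation casts a nonnegative vote for each direction:
\begin{equation}
q(v;\by)\triangleq\left(1-(\by^Tv)^2/78\right)^2 .
\end{equation}
If $\by$ comes from component $i$, then $\by^Tv/\sqrt{26}\sim\mathcal{N}(0,a_i(v))$. Its expected vote is therefore $\psi(a_i(v))$, where
\begin{equation}\label{eq:psi}
\psi(a)\triangleq1-\frac{2a}{3}+\frac{a^2}{3},\qquad
\exp(-a)\leq\psi(a)\leq\exp(-a/3)\quad\text{on }[0,1].
\end{equation}
The two bounds follow from $\exp(-a)\leq1-a+a^2/2\leq\psi(a)\leq1-a/3$. One vote says little. However, the product of the votes of $m$ observations from component $i$ has mean $\psi(a_i(v))^m$, which is tiny unless $v$ is nearly normal to that component. We call such a group a \emph{quorum}, and we define the support for $v$ by
\begin{equation}\label{eq:T}
T(v)\triangleq\sum_i\pi_i\,\psi(a_i(v))^m .
\end{equation}
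This function can be estimated without labels. Write $\psi(a)^m=\sum_{j=0}^{2m}c_ja^j$. The formula for Gaussian moments gives, with $(-1)!!=1$,
\begin{equation}\label{eq:Test}
T(v)=\E\sum_{j=0}^{2m}\frac{c_j\,(\by^Tv)^{2j}}{26^j\,(2j-1)!!}.
\end{equation}

We maximize $T$ through the sum-of-squares relaxation \cite{Lasserre}. A \emph{pseudo-expectation} of degree $2\ell$ is a linear functional $\pE$ on the polynomials in $\omega$ of degree at most $2\ell$ such that
\begin{equation}
\pE1=1,\qquad\pE f^2\geq0\ \ (\deg f\leq\ell),\qquad
\pE\big[(\|\omega\|^2-1)f\big]=0\ \ (\deg f\leq2\ell-2).
\end{equation}
Evaluation at a unit vector is an example. Expanding $\pE\|\omega\|^{2j}=1$ and applying the Cauchy--Schwarz inequality shows that $\pE$ maps every monomial into $[-1,1]$. These functionals form a compact spectrahedron whose relative interior contains the uniform distribution on the sphere. Hence the ellipsoid method \cite{GLS} finds one that maximizes a linear objective to within $\eta$, in time polynomial in $(D+1)^\ell$ and in the logarithm of the ratio between the size of the objective and $\eta$.

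The relaxed solution may blend normal vectors of many models, and the quorum selects one of them. Set $\theta\triangleq(\alpha^2/8)\exp(-4\epsilon m)$ and $\eta\triangleq\theta/4$. The search runs as follows.
\begin{enumerate}
\item Estimate $T$ by a sample average $\hat T$ of (\ref{eq:Test}).
\item Find a pseudo-expectation $\pE$ of degree $4m+2$ that maximizes $\pE\,\hat T(v(\omega))$ to within $\eta$.
\item Repeat the following $\lceil4\cdot3^{8m}(8/\alpha^2)^m\log(2/\delta')\rceil$ times. Draw $m$ fresh observations and form
\begin{equation}\label{eq:W}
\boldsymbol{W}(\omega)=\prod_{l=1}^mq(v(\omega);\by_l),\qquad
\pE'[f]=\pE[\boldsymbol{W}f]\big/\pE[\boldsymbol{W}],
\end{equation}
skipping the trial if $\pE[\boldsymbol{W}]=0$. For $\cS_2$, record the vector $\pE'[v]$. For $\cS_1$, record an orthonormal basis of $V$ made of eigenvectors of $\pE'[vv^T]$.
\item Return any recorded $v$ with $\hat T(v)\geq\theta/2$. If there is none, return nothing.
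\end{enumerate}
\begin{thm}\label{thm:search}
The procedure formed by Lemma \ref{lem:dim} and steps 1)--4) is a correct search with probability at least $1-2\delta'$. The number of observations and the running time are at most $(d/\delta')^{O(1)}(\rho m/\alpha)^{O(m)}$.
\end{thm}
\begin{proof}
See Appendix \ref{app:search}.
\end{proof}

\section{Model Classification Scheme}
We next describe how the data are divided. Fix $\delta\triangleq\alpha/200$, and let $L\geq m$ be a parameter that is chosen in (\ref{eq:L}). A binary test on $\R^d$ is a \emph{split} if the models can be partitioned into two nonempty groups so that, for every model, the test assigns an observation from that model to the wrong group with probability at most $\exp(-L)$.

The first test deals with covariances that are too far apart for Theorem \ref{thm:descent}.
\begin{lem}\label{lem:frob}
Under Assumption \ref{as1}, there are a number $\rho=O(L/\alpha^3)$, with $\rho\geq7$, and a procedure with running time $(d/\alpha)^{O(1)}$ that, with probability at least $1-4\delta$, either outputs a split or reports correctly that $\|R_i-R_j\|_F\leq\rho$ for all $i,j$.
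\end{lem}
\begin{proof}
See Appendix \ref{app:frob}.
\end{proof}

The second test uses an accurate normal vector. Let
\begin{equation}
\sigma_0\triangleq\frac{\Delta}{2}\sqrt{\frac{\alpha}{\kappa}},\qquad
J\triangleq\left\lceil\frac{1}{\alpha\delta}\right\rceil,
\end{equation}
and let $t^\circ$ be the least integer with $2^{-t^\circ}\sqrt\gamma\leq\sigma_0\exp(-2L(J+1))$.
\begin{lem}\label{lem:gap}
Let Assumptions \ref{as1}--\ref{as2} hold and let $U_1+\cdots+U_k=\R^d$. Suppose that $\|v\|\geq1/2$ and $\min_iv^TR_iv\leq4^{-t^\circ}\gamma$. Draw $j$ uniformly from $\{1,\ldots,J\}$. With probability at least $1-\delta$, the test
\begin{equation}\label{eq:test}
|v^Tx|\leq h_j\triangleq\sigma_0\exp(-2Lj)
\end{equation}
is a split.
\end{lem}
\begin{proof}
Put $\sigma_i^2=v^TR_iv$. The matrix $\sum_iP_i$ is nonsingular, so
\[
\max_i\sigma_i^2\geq\frac{\alpha}{\kappa}\,v^T\Big(\sum_iP_i\Big)v\geq\sigma_0^2 .
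\]
The intervals $(h_j\exp(-L),h_j\exp(L))$ are disjoint. Hence the chosen interval contains no $\sigma_i$ with probability at least $1-k/J\geq1-\delta$. In that case, a model below the interval violates (\ref{eq:test}) with probability at most $\exp(-2L)$, by Chebyshev's inequality. A model above it satisfies (\ref{eq:test}) with probability at most $\sqrt{2/\pi}\exp(-L)$, by the bound on the Gaussian density. The largest $\sigma_i$ lies above all the intervals and the smallest lies below them, so both groups are nonempty.
\end{proof}

\section{Subspace Recovery with Decision-Making}\label{sec:alg}
The parts are assembled in Algorithm \ref{alg}, which grows a binary tree of tests. A node obtains its observations by drawing fresh ones from (\ref{eq:model}) and retaining those that the tests of its ancestors route to it. Every search is run with $\delta'=\delta/(2t^\circ+2)$. We take
\begin{equation}\label{eq:L}
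H\triangleq d\log(2/\Delta),\qquad L\triangleq C_1\big(\log H+m\log(m/\alpha)\big)
\end{equation}
for a sufficiently large absolute constant $C_1$. The whole run is cut off after $\exp(L)$ operations.

\begin{algorithm}[t]
\caption{(Processing of one node, starting from the root)}\label{alg}
\begin{algorithmic}
\State 1) Compute the span $E$ of $\lceil1/\alpha\rceil\cdot d\lceil\log(d/(\alpha\delta))\rceil$ observations. Work in orthonormal coordinates on $E$.
\State 2) Run the procedure of Lemma \ref{lem:frob}. If it outputs a test, go to step 6).
\State 3) Run a search over $\cS_1$. If it returns nothing, output $E$ and close the node. Otherwise, call the result $v_0$.
\State 4) Perform $t^\circ$ steps of the masked descent (\ref{eq:mask})--(\ref{eq:update}).
\State 5) Form the test (\ref{eq:test}) with $v=v_{t^\circ}$.
\State 6) Create one child for each outcome of the test, and process both children.
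\end{algorithmic}
\end{algorithm}

After step 2), the work at a node proceeds in three phases:
\begin{enumerate}
\item Commitment: a quorum selects a direction that is roughly normal to one of the models at the node. By Theorem \ref{thm:search}, it does so unless all of these models fill $E$.
\item Adaptation: the mask suppresses the models that disagree with this direction, and the error is halved at each step according to Theorem \ref{thm:descent}.
\item Classification: the refined direction divides the models into two groups by Lemma \ref{lem:gap}. Each group is again a mixture of the form (\ref{eq:model}).
\end{enumerate}

\section{Applications}
We first consider the regression model of \cite{LL18}.
\begin{cor}
With probability $p_i\geq\alpha$, let $\boldsymbol{u}\sim\mathcal{N}(0,C_i)$ and $\boldsymbol{r}=w_i^T\boldsymbol{u}$. Suppose that the unknown parameters satisfy $\kappa^{-1}I\preceq C_i\preceq I$, $\|w_i\|\leq1$, and $\|w_i-w_j\|\geq\Delta$ for $i\neq j$, where $\Delta\leq1$. Then all $w_i$ can be recovered exactly from copies of $(\boldsymbol{u},\boldsymbol{r})$, with probability at least $0.9$ and at the cost (\ref{eq:cost}).
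\end{cor}
\begin{proof}
Under model $i$, the vector $\mathrm{col}\{\boldsymbol{u},\boldsymbol{r}\}/\sqrt2$ is Gaussian on the hyperplane normal to $n_i=\mathrm{col}\{w_i,-1\}$. The nonzero eigenvalues of its covariance lie in $[1/(2\kappa),1]$. The angle $\phi$ between $n_i$ and $n_j$ satisfies
\[
\sin^2\phi=\frac{\|n_i\wedge n_j\|^2}{\|n_i\|^2\|n_j\|^2}\geq\frac{\|w_i-w_j\|^2}{4}.
\]
The least eigenvalue of $P_i+P_j$ is therefore $1-|\cos\phi|\geq\Delta^2/8$. Theorem \ref{thm:main} applies with parameters $2\kappa$ and $\Delta/3$, and each hyperplane determines its $w_i$.
\end{proof}

The second application is the semi-random model of \cite{SC12}, with subspaces of equal dimension. No condition on their affinity is required.
\begin{cor}
Let each observation be uniform on the unit sphere of $U_i$ with probability $p_i\geq\alpha$, where all $U_i$ have the same known dimension $s$. Under Assumption \ref{as2}, the subspaces can be recovered exactly, with probability at least $0.9$, in time $(d\log(2/\Delta))^{O(1)}\alpha^{-O(\log(1/\alpha))}$.
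\end{cor}
\begin{proof}
Multiply each observation by an independent $\chi_s$ variable. This gives (\ref{eq:model}) with $R_i=P_i$ and $\kappa=1$.
\end{proof}

\section{Concluding Remarks}
We showed that subspace clustering with well-conditioned Gaussian data does not require time exponential in the number of subspaces, whatever their dimensions and positions. The saving comes from never trying to isolate a prescribed model. It suffices that some model wins the quorum, because one accurate normal vector already divides the problem in two.

The result has limits. The running time is quasi-polynomial, and we do not know whether polynomial time is possible in this generality. The exponent grows linearly with $\kappa$, and its constant is far too large for practical use. The data are assumed to be noiseless, zero-mean, and Gaussian, and the identity (\ref{eq:Test}) depends on the last two properties. Extensions to affine subspaces and to noisy data would need further ideas.

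\appendices
\section{Proof of Theorem \ref{thm:descent}}\label{app:descent}
We argue by induction on $t$. Relation (\ref{eq:rate}) holds for $t=0$; assume that it holds for $t$. Put $b=v_t/\tau_t$ and $s_i=b^TR_ib$, and let $i^\circ$ minimize $s_i$. Then $s_{i^\circ}\leq1/\kappa$.

Under model $i$, write $\bx=R_i^{1/2}\boldsymbol{g}$ with $\boldsymbol{g}$ standard Gaussian. Completing the square in the density of $\boldsymbol{g}$ shows that the observation is kept with probability $(1+s_i)^{-1/2}$. Given that it is kept, it is zero-mean Gaussian with covariance
\begin{equation}\label{eq:Rprime}
R_i'=R_i-\frac{R_ibb^TR_i}{1+s_i},\qquad\text{and}\qquad
\frac{R_i}{1+s_i}\preceq R_i'\preceq R_i .
\end{equation}
The lower bound follows from $(c^TR_ib)^2\leq s_i\,c^TR_ic$. In particular, the overall probability of keeping an observation and the new weight $\pi_{i^\circ}$ are both at least $\alpha/\sqrt2$.

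Let $S_i$ be the covariance of $\by$ under model $i$. After masking, $\bz$ has variance $s_i/(1+s_i)\leq1$, and $R_i'\preceq I$. The variance of $\lambda\bz+u^T\bx$ is thus at most $(|\lambda|+\|u\|)^2\leq2(\lambda^2+\|u\|^2)$, which gives $S_i\preceq I$. The matrix $S_i-\frac12\mathrm{diag}\{0,R_i\}$ has rank at most three and operator norm at most one. Therefore,
\[
\|S_i-S_j\|_F\leq\rho/2+2\sqrt3\leq\rho ,
\]
and the mixture is $\rho$-admissible.

Next, set $u^\circ=-P_{i^\circ}b$. Assumption \ref{as1} gives $\|u^\circ\|^2\leq\kappa s_{i^\circ}\leq1$. Since $b+u^\circ\perp U_{i^\circ}$, the vector $\mathrm{col}\{1,u^\circ\}\in\cS_2$ is a null vector of $S_{i^\circ}$. Hence $i^\circ$ is a target.

A correct search therefore returns $\mathrm{col}\{1,u\}$ with $\|u\|\leq5$ and with $(b+u)^TR_j'(b+u)\leq2\gamma$ for some $j$. Let $A=(b+u)^TR_j(b+u)$. The triangle inequality gives $\sqrt{s_j}\leq\sqrt A+5$, so that $1+s_j\leq51+2A$. From (\ref{eq:Rprime}),
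\[
A\leq2\gamma(1+s_j)\leq102\gamma+4\gamma A .
\]
It follows that $A\leq103\gamma\leq1/(4\kappa)$. Since $v_{t+1}=\tau_t(b+u)$,
\[
v_{t+1}^TR_jv_{t+1}=\tau_t^2A\leq4^{-(t+1)}\gamma .
\]
Finally, $\|v_{t+1}-v_0\|\leq5\sum_{l\geq0}\tau_l=10/\sqrt{1000}<1/2$. This completes the induction.

\section{Proof of Lemma \ref{lem:dim}}\label{app:dim}
Let $\bar S=\sum_i\pi_iS_i$ and $B_i=S_i-\bar S$, so that $\|B_i\|\leq1$ and $\|B_i\|_F\leq\rho$. We write $B_i(f,g)=f^TB_ig$. By Wick's formula and $\sum_i\pi_iB_i=0$, the fourth cumulant tensor of $\by$ is
\begin{align}
\cK(f_1,f_2,f_3,f_4)=\sum_i\pi_i\big[&B_i(f_1,f_2)B_i(f_3,f_4)+B_i(f_1,f_3)B_i(f_2,f_4)\notag\\
&+B_i(f_1,f_4)B_i(f_2,f_3)\big].\label{eq:cum}
\end{align}
In particular, $\|\cK\|_F\leq3\rho^2$. Set $\lambda=\alpha/(32m)$ and $\beta=(\alpha\lambda^2/12)^2$. The entries of $\by^{\otimes2}$ and $\by^{\otimes4}$ have bounded variance. By Chebyshev's inequality, $(d/(\beta\delta'))^{O(1)}$ observations give, with probability at least $1-\delta'$, an empirical covariance $\hat S\succeq0$ and an empirical cumulant $\hat\cK$ with
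\[
\|\hat S-\bar S\|\leq\lambda/2,\qquad\|\hat\cK-\cK\|_F\leq\beta .
\]

View $\hat\cK$ as a matrix whose rows are indexed by its first argument. Let $V_0$ be spanned by $e$ and the leading $\lceil(3\rho^2+1)^2/\beta^2\rceil$ left singular vectors, or by all of them if there are fewer. Put $A=\hat S+\lambda I$. We define $V$ as the span of $A^{-1}V_0$, the vector $e$, and a least eigenvector of $A$. Its dimension is as claimed.

Let $i$ be a target, and let $w\perp V_0$ be a unit vector. The discarded singular values are at most $\beta$, so $\|\cK(w,\cdot,\cdot,\cdot)\|_F\leq2\beta$. Setting all arguments in (\ref{eq:cum}) equal to $w$ gives $3\sum_j\pi_jB_j(w,w)^2\leq2\beta$, and hence $\sum_j\pi_j|B_j(w,w)|\leq\sqrt\beta$. For any unit vector $f$,
\[
2\sum_j\pi_jB_j(w,f)^2=\cK(w,w,f,f)-\sum_j\pi_jB_j(w,w)B_j(f,f)\leq3\sqrt\beta .
\]
Since $2\pi_i\geq\alpha$, we get $\|B_iw\|^2\leq3\sqrt\beta/\alpha=\lambda^2/4$. Consequently,
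\begin{equation}\label{eq:off}
\|(\hat S-S_i)w\|\leq\lambda\|w\|\qquad\text{for all }w\perp V_0 .
\end{equation}

Now let $n\in\cS$ be the null vector of $S_i$ from the definition of a target. Let $v$ be its orthogonal projection onto $A^{-1}V_0$ with respect to the inner product $f^TAg$, and put $w=n-v$. Then $w\perp V_0$ in the Euclidean sense, and $w^TAv=0$. Using $S_in=0$ and (\ref{eq:off}),
\[
\lambda\|w\|^2\leq w^TAw=w^TAn=w^T(\hat S-S_i)n+\lambda w^Tn\leq2\lambda\|w\|\|n\| .
\]
Thus $\|w\|\leq2\|n\|$ and $w^TAw\leq4\lambda\|n\|^2$. Moreover, $S_i\preceq(2/\alpha)\bar S\preceq(2/\alpha)A$, so
\begin{equation}\label{eq:small}
v^TS_iv=w^TS_iw\leq8\lambda\|n\|^2/\alpha=\|n\|^2/(4m).
\end{equation}

If $\cS=\cS_2$, then $e^Tv=e^Tn=1$, because $e\in V_0$, and $\|v\|\leq3\|n\|<5$. Hence $v\in\cS_2\cap V$, and (\ref{eq:small}) proves the claim. If $\cS=\cS_1$ and $\|v\|\geq1/2$, then $v/\|v\|$ has the required property. In the remaining case $\|w\|\geq1/2$, so the least eigenvalue of $A$ is at most $16\lambda$. The corresponding unit eigenvector $f\in V$ satisfies $f^TS_if\leq32\lambda/\alpha=1/m$.

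\section{Proof of Theorem \ref{thm:search}}\label{app:search}
We use two classical facts.
\begin{itemize}
\item By the theorem of Luk\'acs \cite[Thm.~1.21.1]{Szego}, a polynomial of degree at most $2m+1$ that is nonnegative on $[0,1]$ can be written as $a\,s_1(a)+(1-a)s_2(a)$, where $s_1$ and $s_2$ are sums of squares of polynomials of degree at most $m$.
\item A polynomial $\boldsymbol{X}$ of degree at most $\ell$ in jointly Gaussian variables satisfies $\|\boldsymbol{X}\|_4\leq3^{\ell/2}\|\boldsymbol{X}\|_2$ \cite[Thm.~5.10]{Janson}. Together with H\"older's inequality $\|\boldsymbol{X}\|_2\leq\|\boldsymbol{X}\|_1^{1/3}\|\boldsymbol{X}\|_4^{2/3}$, this gives
\begin{equation}\label{eq:hyper}
\|\boldsymbol{X}\|_2\leq3^{\ell}\|\boldsymbol{X}\|_1 .
\end{equation}
\end{itemize}
We abbreviate $a_i=a_i(v(\omega))$. This polynomial is a sum of squares of affine functions of $\omega$. Modulo $\|\omega\|^2-1$, so is
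\[
26(1-a_i)=(26-\|v\|^2)+v^T(I-S_i)v ,
\]
because $26-\|v\|^2$ reduces to $25$ for $\cS_1$ and to $25\omega_D^2$ for $\cS_2$. The first fact therefore shows that every pseudo-expectation of degree $4m+2$ satisfies
\begin{equation}\label{eq:pos}
\pE f(a_i)\geq0\qquad\text{whenever }\deg f\leq2m+1\text{ and }f\geq0\text{ on }[0,1].
\end{equation}

\emph{Estimation and cost.} As a polynomial in $\omega$, the function $\hat T$ has at most $(D+1)^{4m}$ coefficients. Since $\sum_j|c_j|=2^m$ and $S_i\preceq I$, each coefficient is an average of variables whose second moment is at most $(Dm)^{O(m)}$. With $(Dm)^{O(m)}/(\eta^2\delta')$ observations, Chebyshev's inequality makes the absolute errors of the coefficients sum to at most $\eta$, with probability at least $1-\delta'/2$. We assume this event and the conclusion of Lemma \ref{lem:dim}. Then
\begin{equation}\label{eq:unif}
|\pE\hat T-\pE T|\leq\eta
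\end{equation}
for every pseudo-expectation of degree $4m+2$. In particular, $|\hat T-T|\leq\eta$ on $\cS\cap V$. Since $\eta\geq\alpha^{O(1)}$, all steps respect the stated cost.

\emph{Returned vectors are good.} The functional $\pE'$ in (\ref{eq:W}) is a pseudo-expectation of degree two, because $\boldsymbol{W}$ is the square of a polynomial of degree $2m$. Hence $\|\pE'\omega\|\leq1$, and every recorded vector lies in $\cS\cap V$. If $v$ is returned, then (\ref{eq:psi}) and (\ref{eq:unif}) give
\[
\exp\!\big(-\tfrac m3\min_ia_i(v)\big)\geq T(v)\geq\theta/4=(\alpha^2/32)\exp(-4\epsilon m).
\]
By (\ref{eq:par}), it follows that $\min_ia_i(v)\leq13\epsilon$. Equivalently, $\min_iv^TS_iv\leq338\epsilon=\gamma$.

\emph{The relaxation supports one model.} Suppose from now on that a target exists. By Lemma \ref{lem:dim} and (\ref{eq:psi}), some point of $\cS\cap V$ has $T\geq(\alpha/2)\exp(-1)$. Since $\eta\leq\alpha/64$, the pseudo-expectation found in step 2) satisfies
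\[
\pE T\geq(\alpha/2)\exp(-1)-3\eta\geq\alpha/8 .
\]
There are at most $1/\alpha$ components, so some index $j$ has $\pi_jZ\geq\alpha^2/8$, where $Z\triangleq\pE\,\psi(a_j)^m$. By (\ref{eq:pos}), we have $Z\leq1$. Therefore,
\begin{equation}\label{eq:heavy}
\pi_j\geq\alpha^2/8\qquad\text{and}\qquad Z\geq\alpha^2/8 .
\end{equation}
For $\epsilon\leq a\leq1$,
\[
(a-\epsilon)\psi(a)^m\leq\exp(-m\epsilon/3)\cdot\max_{s\geq0}s\exp(-ms/3)\leq\frac{\alpha^2}{32}\cdot\frac3m\leq\epsilon Z .
\]
For $0\leq a\leq\epsilon$, the left-hand side is nonpositive. Applying (\ref{eq:pos}) to $f(a)=\epsilon Z-(a-\epsilon)\psi(a)^m$ gives
\begin{equation}\label{eq:tilt}
\pE\big[a_j\psi(a_j)^m\big]\leq2\epsilon Z .
\end{equation}

\emph{A quorum selects this model.} Consider one trial in step 3). With probability $\pi_j^m\geq(\alpha^2/8)^m$, all $m$ observations come from component $j$; condition on this event. Define the nonnegative random variables
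\[
\boldsymbol{X}=\pE[\boldsymbol{W}],\qquad\boldsymbol{Y}=\pE[a_j\boldsymbol{W}].
\]
The observations are independent of each other and of $\pE$. By linearity and (\ref{eq:tilt}), we have $\E\boldsymbol{X}=Z$ and $\E\boldsymbol{Y}\leq2\epsilon Z$. Let $\mathcal{G}$ be the event $\boldsymbol{Y}<4\epsilon\boldsymbol{X}$. The variable $\boldsymbol{X}$ is a polynomial of degree at most $4m$ in Gaussian variables. The Cauchy--Schwarz inequality and (\ref{eq:hyper}) give
\[
2\epsilon Z\leq\E[4\epsilon\boldsymbol{X}-\boldsymbol{Y}]\leq4\epsilon\,\E[\boldsymbol{X}1_{\mathcal{G}}]\leq4\epsilon\cdot3^{4m}Z\,\Pr(\mathcal{G})^{1/2}.
\]
Thus $\Pr(\mathcal{G})\geq3^{-8m}/4$. By the choice of the number of trials, $\mathcal{G}$ occurs in some trial with probability at least $1-\delta'/2$.

In such a trial, $\boldsymbol{X}>0$ and $\pE'a_j<4\epsilon$. For $\cS_2$, the matrix $\pE'[vv^T]-\pE'[v]\pE'[v]^T$ is positive semidefinite, so $a_j(\pE'[v])\leq\pE'a_j$. For $\cS_1$, the matrix $\pE'[vv^T]$ is positive semidefinite with unit trace, so $\pE'a_j$ is a convex combination of the values of $a_j$ at the recorded eigenvectors. In both cases, some recorded $v$ has $a_j(v)\leq4\epsilon$. By (\ref{eq:psi}) and (\ref{eq:heavy}), this vector satisfies $T(v)\geq\theta$. Hence $\hat T(v)\geq3\theta/4$, and step 4) returns a vector. The three failure probabilities add up to $2\delta'$.

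\section{Proof of Lemma \ref{lem:frob}}\label{app:frob}
For a symmetric matrix $G$, put $\mu_i=\mathrm{Tr}(GR_i)$ and $\bar\mu=\sum_ip_i\mu_i$. Then
\begin{equation}\label{eq:var}
\mathrm{Var}(\bx^TG\bx)=\sum_ip_i(\mu_i-\bar\mu)^2+2\sum_ip_i\big\|R_i^{1/2}GR_i^{1/2}\big\|_F^2 .
\end{equation}
The last term lies in $[0,2\|G\|_F^2]$. The left-hand side is a quadratic form in $G$. With $(d/\delta)^{O(1)}$ observations, we estimate it to within one, uniformly over $\|G\|_F=1$, with probability at least $1-\delta$. Let $\Lambda$ be the largest eigenvalue of the estimated form, and set
\[
\Gamma=\frac{32L}{\alpha\delta},\qquad\rho=2\sqrt{\frac{\Gamma^2+4}{\alpha}} .
\]

Suppose first that $\Lambda\leq\Gamma^2+3$. Let $\bar R=\sum_jp_jR_j$, and take $G$ proportional to $R_i-\bar R$ in (\ref{eq:var}). This gives $\alpha\|R_i-\bar R\|_F^2\leq\Gamma^2+4$ for every $i$, and we report the bound $\rho$.

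Otherwise, let $G$ be a top eigenvector with $\|G\|_F=1$. By (\ref{eq:var}), the values $\mu_i$ have variance at least $\Gamma^2$, so $\max_i\mu_i-\min_i\mu_i\geq\Gamma$. Under model $i$,
\[
\bx^TG\bx-\mu_i=\sum_l\lambda_l(\boldsymbol{g}_l^2-1),\qquad\sum_l\lambda_l^2\leq1 ,
\]
with independent standard Gaussian variables $\boldsymbol{g}_l$. For $|s|\leq1/4$, we have $\log\E\exp(s(\boldsymbol{g}_l^2-1))\leq2s^2$. The Chernoff bound then gives, under model $i$,
\begin{equation}\label{eq:tail}
\Pr\big(|\bx^TG\bx-\mu_i|\geq8L\big)\leq2\exp(1/8-2L)\leq\exp(-L).
\end{equation}

Draw $n_0=\lceil\alpha^{-1}\log(1/(\alpha\delta))\rceil$ fresh observations. Choose $h$ uniformly between the smallest and the largest of their values $\bx^TG\bx$. Every model is represented, except with probability $\delta$. Every value is within $8L$ of the mean of its model, except with probability $n_0\exp(-L)\leq\delta$; here we use $L\geq m$.

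On these events, the interval from which $h$ is drawn has length at least $\Gamma/2$ and lies in $[\min_i\mu_i-8L,\ \max_i\mu_i+8L]$. Hence $h$ is within $8L$ of some $\mu_i$ with probability at most $32Lk/\Gamma\leq\delta$. If it is not, then $\min_i\mu_i<h<\max_i\mu_i$, and (\ref{eq:tail}) shows that the test $x^TGx\leq h$ is a split.

\section{Proof of Theorem \ref{thm:main}}\label{app:main}
We first analyze an \emph{ideal run}. It has no cutoff, and each observation is routed by its hidden label, according to the partition associated with each split. It is stopped as soon as a step fails, that is, when a computed span is wrong, a search is not correct, or the conclusion of Lemma \ref{lem:frob} or \ref{lem:gap} does not hold.

In the ideal run, each node corresponds to a nonempty set $\mathcal{I}$ of models and receives independent observations from exactly that sub-mixture. Renormalization only increases the weights, so Assumptions \ref{as1}--\ref{as2} remain valid. Every split is nontrivial, so there are fewer than $2/\alpha$ nodes.

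Consider one node. Divide the observations of step 1) into $d$ equal blocks. A given model is absent from a given block with probability at most $\alpha\delta/d$. Thus, except with probability $\delta$, every model in $\mathcal{I}$ appears at least $d$ times, and then $E=\sum_{i\in\mathcal{I}}U_i$ almost surely. Step 2) fails with probability at most $4\delta$. If it outputs no test, then the mixture at the node is $\rho$-admissible, and there are two cases.
\begin{itemize}
\item Suppose that $U_i=E$ for all $i\in\mathcal{I}$. Then $v^TR_iv\geq1/\kappa>\gamma$ for every unit vector $v\in E$. A correct search in step 3) returns nothing, and the node outputs $E$.
\item Suppose that $U_i\neq E$ for some $i\in\mathcal{I}$. Then $i$ is a target for $\cS_1$, and a correct search returns a vector $v_0$ as required by Theorem \ref{thm:descent}. By that theorem, $v_{t^\circ}$ satisfies the hypotheses of Lemma \ref{lem:gap} in the space $E$. Step 5) therefore produces a split, except with probability $\delta$.
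\end{itemize}
By Theorem \ref{thm:search}, the at most $t^\circ+1$ searches are all correct except with probability $\delta$. The ideal run thus fails with probability at most $7\delta\cdot2/\alpha=0.07$. If it does not fail, then its leaves partition the models, and each leaf outputs the common subspace of its models.

We next bound the cost. We have $\kappa\leq m\leq L$, $\rho=O(L/\alpha^3)$, and $t^\circ=O(L/\alpha^2+\log(\kappa/(\alpha\Delta)))$. Until a step fails, an observation reaches a given node with probability at least $\alpha$, and it then passes a mask with probability at least $\alpha/2$. By Theorem \ref{thm:search} and Lemma \ref{lem:frob}, the expected number of operations and observations in the ideal run is at most
\[
N\triangleq H^C(L/\alpha)^{Cm},
\]
where $C$ is an absolute constant that does not depend on $C_1$. Since $\log L\leq\log(2Cm)+L/(2Cm)$,
\[
\log N\leq C\log H+Cm\log(2Cm/\alpha)+L/2 .
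\]
For $C_1$ large enough in (\ref{eq:L}), this gives $N\leq\alpha\exp(L)/100$. By Markov's inequality, the ideal run exceeds $\exp(L)$ operations with probability at most $0.01$.

Finally, run the actual algorithm and the ideal run on the same observations and with the same random choices. They coincide until a split misroutes an observation or the cutoff is reached. A fresh observation is independent of the splits already built and meets at most $k$ of them. Given the past, it is therefore misrouted with probability at most $k\exp(-L)$. The probability of any misrouting is at most $kN\exp(-L)\leq0.01$.

The algorithm thus succeeds with probability at least $1-0.07-0.01-0.01>0.9$. Its cost is at most $\exp(L)=H^{C_1}(m/\alpha)^{C_1m}$, which is of the form (\ref{eq:cost}) by (\ref{eq:par}).

\end{document}
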